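\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[inline]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\m}{\mathsf}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dev}{dev}

\title[Two weakly coupled continuum polymers]{The free energy of two weakly coupled continuum directed polymers}
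\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two copies of the continuum directed random polymer in the same white noise, coupled by $\e$ times their intersection local time. This is the two-replica problem of Parisi and M\'ezard. We show that the free energy $\psi(\e)$ gained per unit length has the following properties:
\begin{enumerate}
\item $\psi(\e)=0$ for every repulsive coupling $\e<0$.
\item $\psi(\e)-\e/6$ is of order $\e^{4/3}$, up to logarithmic factors, as $\e\downarrow0$.
\end{enumerate}
Thus the overlap per unit length jumps from $0$ to $1/6$ at $\e=0$, and then increases like $\e^{1/3}$. As a consequence, the quenched large deviation cost for two uncoupled polymers to have overlap density above $1/6+\delta$ is of order $\delta^4$, again up to logarithms.

The coupled model has no known integrable structure. A key ingredient is a bound on the probability that independent samples of it avoid each other, which we obtain from shear invariance and a correlation inequality.
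\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The continuum directed random polymer (CDRP) is the random path measure associated with the stochastic heat equation
\begin{equation}\label{she}
\partial_tG=\tfrac12\partial_{xx}G+\sqrt v\,G\,\xi .
\end{equation}
Here $\xi$ is a space-time white noise and $v>0$ is its intensity. We take $v=1$ in this introduction. Formally, the CDRP is a Brownian bridge reweighted by the exponential of the integral of $\xi$ along the path. It was constructed in \cite{akq}.

Let $Q$ be the CDRP from $(0,0)$ to $(T,0)$. Two independent samples $X_1,X_2$ from $Q$, in the same noise, are called \textit{replicas}. Their \textit{overlap} is the intersection local time
\[
O=\int_0^T\delta\big(X_1(t)-X_2(t)\big)\,dt .
\]
For $\e\in\R$, the coupled free energy and the coupled measure are
\begin{equation}\label{def:psi}
\Psi_T(\e):=\log Q^{\otimes2}\big(e^{\e O}\big),\qquad \mu_\e:=e^{\e O-\Psi_T(\e)}\,Q^{\otimes2}.
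\end{equation}

Parisi \cite{par} and M\'ezard \cite{mez} introduced this coupling in 1990 to test in what sense the polymer is a glass. Together with the droplet theory of Fisher, Huse and Hwa \cite{fh,hf}, their work suggests three behaviors:
\begin{itemize}[leftmargin=20pt]
\item Repulsive regime ($\e<0$): However weak the repulsion, the replicas move into different valleys of the energy landscape, at no cost per unit length.
\item Uncoupled regime ($\e=0$): The replicas share one valley, except on rare stretches, called \textit{droplets}, where two valleys are almost tied. Droplet sizes have a power-law tail.
\item Attractive regime ($\e>0$): Long droplets are suppressed. Since droplets exist on all scales, the response to $\e$ should be singular.
\end{itemize}
In this work we prove that the transition at $\e=0$ is of first order, and we determine the exponent of the singularity on the attractive side.

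\subsection{Main results}

Throughout the paper $T$ is an integer.

\begin{theorem}[Coupled free energy]\label{main}
For each $\e\le1$, $\Psi_T(\e)/T$ converges in $L^1$ to a constant $\psi(\e)$ as $T\to\infty$. We have the following:
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item\label{maina} $\psi(\e)=0$ for all $\e\le0$.
\item\label{mainb} There exists $C>0$ such that for all sufficiently small $\e>0$,
\[
\e^{4/3}|\log\e|^{-C}\le\psi(\e)-\frac\e6\le\e^{4/3}|\log\e|^{C}.
\]
\end{enumerate}
\end{theorem}

Our next result describes the overlap itself, with and without coupling.

\begin{corollary}[Overlap]\label{cor}
There exists $C>0$ such that the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item For $\e<0$ and $a>0$, $\mu_\e(O\ge aT)\to0$ in probability as $T\to\infty$. For sufficiently small $\e>0$,
\[
\mu_\e\Big(\e^{1/3}|\log\e|^{-C}\le\frac OT-\frac16\le\e^{1/3}|\log\e|^{C}\Big)\longrightarrow1\quad\text{in probability}.
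\]
\item For sufficiently small $\delta>0$, with probability tending to $1$ as $T\to\infty$,
\[
\delta^4|\log\delta|^{-C}\le-\frac1T\log Q^{\otimes2}\Big(\frac OT\ge\frac16+\delta\Big)\le\delta^4|\log\delta|^{C}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
The proof gives Theorem \ref{main}\ref{mainb} with $C=118$. We expect that the logarithms can be removed, but we do not prove this. For comparison, without disorder the free energy is $\e^2/4$ for $\e>0$, and the transition is continuous.
\end{remark}

\subsection{Proof ideas}\label{sec:ideas}

We begin with a heuristic for the exponent. In the droplet picture, a given time lies in a droplet of duration at least $u$ with probability about $u^{-1/3}$. Separating for a time $u$ costs the coupled replicas an energy of order $\e u$. Hence droplets longer than $m:=1/\e$ disappear, and the overlap density increases by $m^{-1/3}=\e^{1/3}$.

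\subsubsection{Reduction to four replicas}
Let $(X_1,X_2)$ and $(X_3,X_4)$ be independent samples of the coupled measure, and let $O_{ij}$ be the overlap of $X_i$ and $X_j$. We increase the coupling and the noise intensity at the same rate. Along this path the derivative of the free energy is twice the mean of $O_{12}-O_{13}$, and at its starting point the free energy is explicit. This produces the term $\e/6$. It remains to show that $O_{12}-O_{13}$ has mean about $\e^{1/3}T$.

\subsubsection{Meeting of replicas}
The main estimate (Proposition \ref{p:meet}) says that $X_1$ and $X_3$ avoid each other on an interval of length $u\le 2m$ with probability at most $u^{-1/3}$, up to logarithms. Shear invariance survives the coupling. It shows that, apart from an event of this probability, the two paths are parallel on a scale somewhat below $u^{2/3}$. We then rule out paths that are parallel and disjoint. Given one path, the noise away from it is stochastically smaller than fresh noise. The other path is therefore confined to a thin tube in an ordinary environment, where it loses free energy.

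\subsubsection{Upper and lower bounds}
For the upper bound we exchange $X_2$ and $X_3$ between two meeting times. This turns $O_{12}$ into $O_{13}$ locally, and it changes the weight very little when the meeting times are close.

For the lower bound we apply a field that pushes the paths out of their valley. On the way, the Gibbs measure has to split into two macroscopic parts. The meeting estimate limits how fast mass can move, so the splitting persists for a fraction $m^{-1/3}$ of the field strengths. By shear invariance it also occurs with this probability at zero field. A Cram\'er--Rao type inequality converts this into a lower bound on $O_{12}-O_{13}$.

\subsection{Related works}

\subsubsection*{Physics literature}
The instability under weak repulsion was observed numerically in \cite{mez}, following the replica analysis in \cite{par}. It was studied further by renormalization \cite{muk} and by scaling arguments \cite{sy}. The heuristic above rests on the droplet theory of \cite{fh,hf}; see also \cite{mg} for loops formed by two replicas. The use of shear invariance to compute thermal fluctuations, as in Lemma \ref{l:sts}, appears in \cite{hf}. We are not aware of an earlier rigorous determination of $\psi$ on either side of $\e=0$, nor of an earlier statement of the exponent $4/3$ for it.

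\subsubsection*{Mathematics literature}
Positive overlap and path localization in the uncoupled model are studied in \cite{csy,cc,cha,full}, and in \cite{dz} for the CDRP. For recent work on meeting times of uncoupled replicas, see \cite{rszz}, and for the response of the CDRP to a change of temperature, see \cite{ggh}. The coupled free energy appears as an auxiliary quantity in the replica coupling method of Guerra and Toninelli \cite{gt}, which Lacoin \cite{lac} applied to polymers. Our interpolation is of the same type. The device of deducing a confinement cost from the negative mean of the Tracy--Widom law comes from last passage percolation, see e.g.\ \cite{bghh}. The exchange of paths is that of Karlin and McGregor \cite{km}.

\subsection*{Organization}
Section \ref{sec:prelim} collects the known inputs and proves the interpolation formula. Section \ref{sec:local} gives local estimates and the existence of the limit for $\e\ge0$. The meeting estimate is proved in Section \ref{sec:meet}. Sections \ref{sec:upper} and \ref{sec:lower} contain the two bounds on $O_{12}-O_{13}$, and Section \ref{sec:proofs} deduces the main results.

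\subsection*{Notation}
We write $\P,\E$ for probability and expectation over the noise, and $\nu(g)$ for $\int g\,d\nu$. The heat kernel is $p_u(x)=(2\pi u)^{-1/2}e^{-x^2/2u}$. The overlap of $X_i$ and $X_j$ during an interval $I$ is $O^I_{ij}$. Positive constants $c,C$ may change from line to line. They do not depend on $\e$, $T$, the endpoints of the paths, or the parameters $v\in[\frac12,1]$ and $s\in[0,1]$ used below.

\section{The continuum polymer and the coupled measure}\label{sec:prelim}

In this section, we recall the facts about the CDRP that we need and derive two identities for the coupled measure.

\subsection{Polymer measures}
Fix an interval $W=[a,b]$ of length $u$ and endpoints $e=(y,x)$. Let $\B_e$ be the law of the Brownian bridge from $(a,y)$ to $(b,x)$, and let $Q_e$ be the CDRP with these endpoints. With $G$ the Green's function of \eqref{she}, set
\[
Z_e:=G(a,y;b,x)/p_u(x-y),\qquad M_e:=Z_eQ_e .
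\]
We drop $e$ when $W=[0,T]$ and $e=(0,0)$.

Let $\pi_nX$ be the projection of the space-time occupation measure of $X$ onto the span of the indicators of the dyadic squares of side $2^{-n}$ in $[-2^n,2^n]^2$. Let $\mathcal F_n$ be generated by the integrals of $\xi$ over these squares. Put $O_n(X,X'):=(\pi_nX,\pi_nX')_{L^2}\ge0$ and
\begin{equation}\label{approx}
M_{e,n}(dX):=\exp\Big(\sqrt v\,\xi(\pi_nX)-\frac v2O_n(X,X)\Big)\B_e(dX).
\end{equation}
By \cite[Theorem 4]{qrv}, $M_e$ is the Gaussian multiplicative chaos with these approximations: $M_{e,n}(g)=\E[M_e(g)\mid\mathcal F_n]$. For independent bridges, $O_n\to O$ in every $L^p$, and each exponential moment of $O_n$ is bounded in $n$. The following properties come from \cite{akq,ajrs,qrv}, or from \eqref{approx} by letting $n\to\infty$.

\begin{enumerate}[label=(P\arabic*),leftmargin=32pt,itemsep=3pt]
\item\label{mom} \textit{Moments.} We have $\E[\bigotimes_iM_{e_i}(g)]=\bigotimes_i\B_{e_i}(g\,e^{v\sum_{i<j}O_{ij}})$. Also $\B_e\otimes\B_{e'}(O>x)\le e^{-x^2/u}$ for all $e,e'$. By H\"older's inequality, $g\mapsto\bigotimes_iM_{e_i}(g)$ is bounded from $L^2$ to every $L^p(\P)$, $p<\infty$.

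\item\label{markov} \textit{Markov property.} If $W$ is cut at finitely many times, $M_e$ is obtained by sampling the positions at those times from $\B_e$ and taking the product of the measures $M$ on the subintervals. These factors are independent. The function $G$ is continuous and positive. For fixed times it satisfies $G(y,x)G(y',x')\ge G(y,x')G(y',x)$ whenever $y\le y'$ and $x\le x'$ \cite[Theorem 2.16]{ajrs}.

\item\label{shear} \textit{Shear invariance.} The law of the field $(Z_{(y,x)})$ is unchanged by translating $y$, translating $x$, or exchanging them. For $t\in W$ define
\[
w_t(X):=X(t)-\frac{(b-t)X(a)+(t-a)X(b)}{u}.
\]
Let $\varphi_t(r):=\Cov_{\B_e}(X(r),X(t))$, extended by zero outside $W$, and let $\sigma_t^2:=\varphi_t(t)\le u/4$. Then $\xi^\lambda(r,x):=\xi(r,x+\lambda\varphi_t(r))$ is a white noise. On any interval containing $W$, the measure $e^{\lambda w_t}M[\xi]$ is $e^{\lambda^2\sigma_t^2/2}$ times the image of $M[\xi^\lambda]$ under $X\mapsto X+\lambda\varphi_t$.

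\item\label{root} \textit{Rooting.} For measurable $F\ge0$,
\[
\E\int M_e(dX)\,F(X,M_e,M_{e'})=\int\B_e(dX)\,\E\,F\big(X,e^{vO(X,\cdot)}M_e,e^{vO(X,\cdot)}M_{e'}\big).
\]

\item\label{fkg} \textit{Association.} For deterministic $g,g'\ge0$, the variables $M_e(g)$ and $M_{e'}(g')$ are positively associated. Indeed, their approximations are increasing functions of independent variables, and association is preserved under limits.

\item\label{extra} \textit{Additional noise.} Let $\eta$ be an independent white noise, and let $M^\eta$ be the polymer measure for the noise $\sqrt v\,\xi+\sqrt s\,\eta$. Then $\E_\eta[M^\eta\otimes M^\eta]=e^{sO}M\otimes M$.

\item\label{switch} \textit{Switching.} Suppose a map preserves $\B^{\otimes k}$, the sum of the $k$ occupation measures, and $\sum_{i<j}O_{ij}$. Then it preserves $M^{\otimes k}$. Indeed, the density of $e^{-v\sum_{i<j}O_n(X_i,X_j)}M_n^{\otimes k}$ is a function of $\sum_i\pi_nX_i$.
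\end{enumerate}

\subsection{Inputs from the KPZ equation}
Set $h_e:=u^{-1/3}(\log Z_e+v^2u/24)$. By Brownian scaling, the following results for $v=1$ hold uniformly over $v\in[\frac12,1]$ and $u\ge1$.
\begin{enumerate}[label=(K\arabic*),leftmargin=32pt,itemsep=3pt]
\item\label{tail} For $z\ge0$, $\P(|h_e|\ge z)\le Ce^{-cz^{3/2}}$. This is due to Corwin and Ghosal; see \cite[Section 2.2]{cgh}. In particular $Z_e$ has all negative moments.
\item\label{mean} $\E h_e\le-c$ for all large $u$. This follows from \ref{tail}, the Tracy--Widom limit \cite{acq}, and the fact that this limit has negative mean \cite[Lemma A.4]{bghh}.
\item\label{modulus} For $\delta\in(0,\frac12]$ and $z\ge0$, by \cite[Theorem 1.3]{cgh},
\[
\P\Big(\sup_{0\le x\le\delta u^{2/3}}|h_{(0,x)}-h_{(0,0)}|\ge z\sqrt\delta\Big)\le Ce^{-cz^{3/2}}.
\]
\end{enumerate}

\subsection{The coupled measure}
For noise intensity $v$ and coupling $s\ge0$, define
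\[
\calZ=\calZ_T(v,s):=M^{\otimes2}(e^{sO}),\qquad\mu:=\calZ^{-1}e^{sO}M^{\otimes2}.
\]
Let $(X_1,X_2)$ and $(X_3,X_4)$ be independent samples from $\mu$. We write $\av\cdot=\av\cdot_{v,s}$ for the average over them, and $\Pr,\Ex$ for the joint law of the noise and the four paths. The symbols $\Var$ and $\Cov$ refer to fixed $\xi$.

\begin{proposition}[Interpolation]\label{p:interp}
For $\e\in(0,\frac12]$,
\[
\E\log\calZ_T(1,\e)=\E\log\calZ_T(1-\e,0)+2\int_0^\e\E\av{O_{12}-O_{13}}_{1-\e+s,\,s}\,ds .
\]
\end{proposition}

\begin{proof}
Let $\Phi_n(v,s):=\E\log M_n^{\otimes2}(e^{sO_n})$. Differentiation and Gaussian integration by parts give
\[
\partial_s\Phi_n=\E\av{O_n(X_1,X_2)}_n,\qquad\partial_v\Phi_n=\E\av{O_n(X_1,X_2)-2O_n(X_1,X_3)}_n,
\]
where $\av\cdot_n$ is the approximate Gibbs average. The self-overlaps cancel against the normalization in \eqref{approx}. Integrating along $v=1-\e+s$ yields the formula at level $n$.

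To pass to the limit, note that
\[
M_n^{\otimes k}(g)=\E\Big[M^{\otimes k}\big(g\,e^{-v\sum_{i<j}(O_{ij}-O_n(X_i,X_j))}\big)\,\Big|\,\mathcal F_n\Big].
\]
By \ref{mom}, all numerators and denominators therefore converge in every $L^p$, with bounds uniform in $v$ and $s$. Moreover $M_n^{\otimes2}(e^{sO_n})\ge\E[Z\mid\mathcal F_n]^2$, whose negative moments are bounded by Jensen's inequality and \ref{tail}. Dominated convergence finishes the proof.
\end{proof}

The next lemma shows that the integrand is non-negative and gives a way to bound it from below. For a bounded function $f$ on space-time, write $f(X):=\int f(t,X(t))\,dt$.

\begin{lemma}\label{l:cr}
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item\label{cra} $\Cov(F(X_1),F(X_2))\ge0$ for every square integrable $F$, and $\av{O^W_{12}-O^W_{13}}\ge0$ for every interval $W\subset[0,T]$.
\item\label{crb} Let $f$ be bounded and supported in $W\times\R$, with $\|f\|_2=1$. Set $V:=\Var f(X_1)$. Almost surely,
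\[
\av{O^W_{12}-O^W_{13}}\ge\frac{sV^2}{1+2sV}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\xi$. By \ref{extra}, $\mu$ is the marginal of the probability measure proportional to $\P(d\eta)M^\eta(dX_1)M^\eta(dX_2)$. Given $\eta$, the two paths are i.i.d. Hence $\Cov(F(X_1),F(X_2))$ is the variance of the conditional mean of $F(X_1)$.

Let $a_\eta$ be the conditional mean of the occupation measure of $X_1$ on $W\times\R$, and let $\bar a$ be its average over $\eta$. Using $O_n\to O$, we see that $a_\eta\in L^2$, that $\av{O^W_{12}}$ is the average of $\|a_\eta\|_2^2$, and that $\av{O^W_{13}}=\|\bar a\|_2^2$. So their difference is the average of $\|a_\eta-\bar a\|_2^2$. This proves (a). It also shows that
\[
\av{O^W_{12}-O^W_{13}}\ge\Var\,(a_\eta,f)_{L^2}=\Cov(f(X_1),f(X_2))=:\kappa .
\]

By the Cameron--Martin formula, given $(X_1,X_2)$ the variable $\eta(f)$ is Gaussian with mean $\sqrt s\,(f(X_1)+f(X_2))$ and variance $1$. Therefore
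\[
\Cov\big((a_\eta,f)_{L^2},\eta(f)\big)=\Cov(f(X_1),\eta(f))=\sqrt s\,(V+\kappa),\qquad\Var\eta(f)=1+2s(V+\kappa).
\]
The Cauchy--Schwarz inequality gives $\kappa\ge s(V+\kappa)^2/(1+2s(V+\kappa))$. Part (b) follows because $x^2/(1+2sx)$ is increasing for $x\ge0$.
\end{proof}

\section{Local estimates and existence of the free energy}\label{sec:local}

In this section, we prove estimates on unit time intervals that do not depend on the noise elsewhere. We then deduce that the free energy converges at a polynomial rate.

Let $S\subset[0,T]$ be a union of one or two unit intervals with disjoint interiors. To \textit{switch off} $S$ means to replace $M$ by $\B$ on $S$ and to omit the overlap accumulated during $S$. Write $\calZ^S$ for the resulting partition function.

\begin{lemma}\label{l:local}
We have the following.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item\label{loca} For $p\in\Z$, the conditional expectation of $(\calZ/\calZ^S)^p$ given the noise outside $S$ is at most $C_p$. This remains true if other intervals have already been switched off.
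\item\label{locb} $\Ex\exp(O^I_{ij})\le C$ for every unit interval $I\subset[0,T]$ and all $i\ne j$.
\item\label{locc} If $[a,b]\subset[1,T-1]$ and $b-a\ge1$, then under $\mu$ the pair $(X_1(a),X_1(b))$ has a density $\rho$, and $\E\int\rho^2\le C$.
\item\label{locd} $\Ex X_1(t)^2\le CT^2$ for all $t\in[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be the law of the positions of the pair at the endpoints of the unit intervals, once $S$ is switched off. It is independent of the noise in $S$. By \ref{markov}, $\calZ/\calZ^S$ is the $\nu$-average of the pair partition functions across $S$. These have bounded positive moments by \ref{mom}. They have bounded negative moments by \ref{tail}, since $s\ge0$. Jensen's inequality gives (a).

Let $g\ge0$ be a function of the four paths on $S$. Then $\av g$ is $(\calZ^S/\calZ)^2$ times the $\nu^{\otimes2}$-average of $\bigotimes_{i\le4}M_{e_i}\big(g\,e^{s(O^S_{12}+O^S_{34})}\big)$. By (a), the Cauchy--Schwarz and Minkowski inequalities, and \ref{mom},
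\begin{equation}\label{fe}
\E\av g\le C\sup\Big[\B^{\otimes8}\Big(g(X_1,\dots,X_4)\,g(X_5,\dots,X_8)\,e^{2\sum_{i<j}O^S_{ij}}\Big)\Big]^{1/2},
\end{equation}
where the supremum is over all endpoints of the bridges on $S$. Taking $g=\exp(O^I_{ij})$ proves (b).

For (c), use the unit intervals centered at $a$ and $b$, and take
\[
g=p_\delta(X_1(a)-X_3(a))\,p_\delta(X_1(b)-X_3(b)).
\]
Given the positions at times $a$ and $b$, the exponential in \eqref{fe} has bounded mean. Also $\B^{\otimes4}(g)\le C$ uniformly in $\delta$. Now $\av g$ is the squared $L^2$ norm of the law of $(X_1(a),X_1(b))$ convolved with $p_{\delta/2}^{\otimes2}$. Letting $\delta\downarrow0$ proves (c).

Finally, by Jensen's inequality, \ref{mom} and \ref{tail},
\[
\frac{\Ex X_1(t)^2}{4T}\le\E\log\av{e^{X_1(t)^2/4T}}\le\log\B^{\otimes2}\big(e^{X_1(t)^2/4T+2O}\big)-2\E\log Z\le CT.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:limit}
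For $s\in[0,1]$, $T^{-1}\log\calZ_T(1,s)$ converges in $L^1$ to a constant $\phi(s)$. For $T\ge3$,
\[
\big|T^{-1}\E\log\calZ_T(1,s)-\phi(s)\big|\le CT^{-1/2}\log T .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first prove concentration, by the martingale method (cf.\ \cite{csy}). Reveal the noise in the intervals $S_j=[j-1,j]$ one at a time. Since $\calZ^{S_j}$ does not depend on the noise in $S_j$, the $j$-th martingale difference of $\log\calZ$ is that of $\log(\calZ/\calZ^{S_j})$. By Lemma \ref{l:local}\ref{loca}, its absolute value has a bounded conditional exponential moment. Hence
\begin{equation}\label{conc}
\E\exp\big(\theta(\log\calZ-\E\log\calZ)\big)\le e^{C\theta^2T},\qquad|\theta|\le1 .
\end{equation}
The same holds for $\bar\calZ$, the partition function with $S_1$ and $S_T$ switched off.

\medskip
\noindent\textbf{Step 2.} We compare the horizons $T$ and $nT$. Let $\bar G_j(y,x)$ be the Green's function on $[(j-1)T,jT]$ for the noise $\xi+\sqrt s\,\eta$, with the noise removed from the first and last unit intervals. Let $Y_j(y,x)$ be its $L^2$ norm with respect to $\eta$. By \ref{shear} and \ref{extra}, $Y_j(y,x)$ has the law of $p_T(x-y)\bar\calZ^{1/2}$.

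Let $Y$ be the same norm of the kernel composition $(\bar G_1\cdots\bar G_n)(0,0)$. By Lemma \ref{l:local}\ref{loca},
\[
2\E\log Y=\E\log\calZ_{nT}+O(n+\log T),\qquad\E\log\bar\calZ=\E\log\calZ_T+O(1).
\]
At each junction the composition contains a free heat kernel of duration $2$, and
\[
p_1(z)p_1(z')\le p_2(z-z')\le C\sum_{k\in\Z}p_1(z-k)p_1(k-z').
\]
Minkowski's inequality and the independence of $\eta$ in different blocks now give, with $k_0=0$,
\[
\prod_{j=1}^nY_j(0,0)\le Y\le C^n\sum_{k_1,\dots,k_n\in\Z}\ \prod_{j=1}^nY_j(k_{j-1},k_j).
\]
The left inequality yields $2\E\log Y\ge n(\E\log\bar\calZ-C\log T)$. For the right one take $\theta=T^{-1/2}$. Using the subadditivity of $x\mapsto x^\theta$ and \eqref{conc},
\[
\theta\,\E\log Y\le\log\E Y^\theta\le n\log\Big(C\,\E\bar\calZ^{\theta/2}\sum_kp_T(k)^\theta\Big)\le n\Big(\frac\theta2\E\log\bar\calZ+C\log T\Big).
\]
Thus $a_T:=T^{-1}\E\log\calZ_T$ satisfies $|a_{nT}-a_T|\le CT^{-1/2}\log T$ for all $n$. Comparing both $a_T$ and $a_{T'}$ with $a_{TT'}$ shows that the sequence is Cauchy, with the stated rate. Convergence in $L^1$ follows from \eqref{conc}.
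\end{proof}

\section{Meeting estimates for the coupled measure}\label{sec:meet}

The goal of this section is to prove the following estimate. Here and in the next two sections, $\e>0$ is sufficiently small and
\begin{equation}\label{scales}
m:=1/\e,\qquad L:=\log m,\qquad T:=\lceil m^4\rceil,\qquad v\in[\tfrac12,1],\qquad s\in[0,\e].
\end{equation}
We call an event \textit{negligible} if its probability is at most $Ce^{-cL^2}$.

\begin{proposition}\label{p:meet}
Let $W\subset[1,T-1]$ be an interval of length $u\in[1,2m]$. Then
\[
\Pr\big(X_1(t)\ne X_3(t)\text{ for all }t\in W\big)\le CL^{10}u^{-1/3}.
\]
\end{proposition}

We first prove two lemmas for uncoupled polymers with fixed endpoints, and then transfer them to $\mu$.

\subsection{Polymers with fixed endpoints}
Write $\dev_W(X):=\sup_{t\in W}|w_t(X)|$ for the distance of $X$ from its chord.

\begin{lemma}\label{l:dev}
For all large $m$, with $L=\log m$, every interval $W$ of length $u\in[1,2m]$, and every $e$,
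\[
\E\,Q_e\big(\dev_W>L^2u^{2/3}\big)\le e^{-cL^4}.
\]
\end{lemma}

\begin{proof}
Set $r=\frac12L^2u^{2/3}$ and $\lambda=4r/u$. By \ref{shear}, for each $t\in W$,
\[
Q_e(w_t>r)\le e^{-\lambda r+\lambda^2u/8}\,\frac{Z_e[\xi^\lambda]}{Z_e[\xi]}=e^{-L^4u^{1/3}/2}\,\frac{Z_e[\xi^\lambda]}{Z_e[\xi]}.
\]
By \ref{tail}, the ratio is at most $e^{2L^3u^{1/3}}$ except with probability $Ce^{-cL^{9/2}}$. The same bound holds for $-w_t$. Take a union bound over a grid of times of mesh $m^{-2}$.

Let $\m A$ be the event that $t\mapsto w_t$ oscillates by more than $1$ on some grid interval. Then $\E M_e(\m A)=\B_e(\m A)\le e^{-cm^2}$. Hence $\E Q_e(\m A)\le\P(Z_e<e^{-3m})+e^{3m-cm^2}$, which is at most $e^{-cL^4}$ by \ref{tail}.
\end{proof}

Given $K\in\mathbb N$, divide $W$ into $K$ blocks of length $\ell=u/K$, with endpoints $t_0<\dots<t_K$. For $\delta>0$, let $\m{Tube}(X)$ be the set of paths $X'$ with
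\[
|w_{t_j}(X')-w_{t_j}(X)|\le\delta\ell^{2/3}\qquad\text{for all }0\le j\le K.
\]
Let $\m{Par}(X)$ be the set of $X'\in\m{Tube}(X)$ that do not meet $X$ in $W$.

\begin{lemma}[No disjoint parallel paths]\label{l:tube}
There exist constants $\delta,\ell_0>0$ such that for all $K\ge1$, $\ell\ge\ell_0$ and $e,e'$,
\[
\E\int Q_e(dX)\,Q_{e'}(\m{Par}(X))\le Ce^{-cK}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} We bound the weight of the tube around a deterministic path $X$. A path with endpoints $e'$ in $\m{Tube}(X)$ lies at time $t_j$ in a deterministic interval $J_j$ of length $2\delta\ell^{2/3}$. Let $h^j$ be the field $h$ for the $j$-th block. By \ref{markov},
\[
\log M_{e'}(\m{Tube}(X))\le-\frac{v^2u}{24}+\ell^{1/3}\sum_{j=1}^K\ \sup_{y\in J_{j-1},\,x\in J_j}h^j_{(y,x)}.
\]
Let $y_*=\min J_{j-1}$ and $x^*=\max J_j$. The total positivity in \ref{markov} gives
\[
h^j_{(y,x)}\le h^j_{(y_*,x^*)}+\big|h^j_{(y_*,x)}-h^j_{(y_*,x^*)}\big|+\big|h^j_{(y,x^*)}-h^j_{(y_*,x^*)}\big|+4\delta^2 .
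\]
The last term bounds the contribution $\ell^{-4/3}(y-y_*)(x^*-x)$ of the heat kernels. Let $U_j$ be the supremum of the right side over $y\in J_{j-1}$ and $x\in J_j$.

The $U_j$ are independent. By \ref{shear}, \ref{tail} and \ref{modulus}, they have uniformly exponential tails, and $\E U_j\le\E h^j_{(0,0)}+C\sqrt\delta$. By \ref{mean} we may fix $\delta$, $\ell_0$ and $c_0>0$ so that $\E U_j\le-2c_0$. Chernoff's bound gives
\begin{equation}\label{tubecost}
\sup_X\P\big(M_{e'}(\m{Tube}(X))>\kappa\big)\le e^{-cK},\qquad\kappa:=\exp\Big(-\frac{v^2u}{24}-c_0K\ell^{1/3}\Big).
\end{equation}

\medskip
\noindent\textbf{Step 2.} We now let $X$ be sampled from $Q_e$. Since $O(X,\cdot)=0$ on $\m{Par}(X)$, \ref{root} gives
\[
\E\int Q_e(dX)\,\ind\{M_{e'}(\m{Par}(X))>\kappa\}=\int\B_e(dX)\,\E\left[\frac{\ind\{M_{e'}(\m{Par}(X))>\kappa\}}{M_e(e^{vO(X,\cdot)})}\right].
\]
For fixed $X$, \ref{fkg} bounds the inner expectation by
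\[
\P\big(M_{e'}(\m{Par}(X))>\kappa\big)\cdot\E\big[1/M_e(e^{vO(X,\cdot)})\big].
\]
The first factor is at most $e^{-cK}$ by \eqref{tubecost}. By \ref{root} again, the $\B_e$-integral of the second factor is $\E Q_e(1)=1$. So the left side above is at most $e^{-cK}$.

Finally, \ref{tail} with $z=c_0K^{2/3}/2$ shows that $Z_{e'}\ge\kappa\,e^{c_0K\ell^{1/3}/2}$ except with probability $Ce^{-cK}$. Outside the two exceptional events, $Q_{e'}(\m{Par}(X))\le e^{-c_0K\ell^{1/3}/2}$. This proves the lemma.
\end{proof}

\subsection{Passing to the coupled measure}

\begin{lemma}[Transfer]\label{l:transfer}
Let $W=[a,b]\subset[1,T-1]$ have length in $[1,2m]$, and let $\m A$ be a measurable set of pairs of paths on $W$. Then
\[
\Pr\big((X_1,X_3)|_W\in\m A\big)\le e^{CL^2}\sup_{e,e'}\E\,Q_e\otimes Q_{e'}(\m A)+Ce^{-L^2/2}.
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the density of $e=(X_1(a),X_1(b))$, and put $N=e^{L^2}$. Call the pair $(X_1,X_2)$ \textit{good} if
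\[
O^W_{12}\le3mL^2,\qquad e\in[-N,N]^2,\qquad\rho(e)\le N.
\]
Since $\mu(\rho(e)>N)\le N^{-1}\int\rho^2$, parts \ref{locb}--\ref{locd} of Lemma \ref{l:local} show that the pair is good except with probability $Ce^{-L^2/2}$.

Condition on $X_2$ and on $X_1$ outside $(a,b)$. By \ref{markov}, the law of $X_1|_W$ is $e^{sO^W_{12}}Q_e$ divided by a normalization that is at least $1$. As $sm\le1$, the law of $X_1|_W$ under $\mu$, restricted to good pairs, is dominated by the measure
\[
e^{3L^2}N\int_{[-N,N]^2}Q_e\,de .
\]
The same is true for $X_3$. Multiplying the two bounds and taking expectations proves the lemma.
\end{proof}

Together with Lemma \ref{l:dev}, this shows that for each such $W$ and each $i$,
\begin{equation}\label{devneg}
\big\{\dev_W(X_i)>L^2|W|^{2/3}\big\}\text{ is negligible.}
\end{equation}

\begin{lemma}[Thermal fluctuations]\label{l:sts}
For $t\in W\subset[0,T]$, we have $\Ex\big(w_t(X_1)-w_t(X_3)\big)^2\le|W|/2$.
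\end{lemma}

\begin{proof}
The overlap does not change when both paths are shifted by $\lambda\varphi_t$. So by \ref{shear},
\begin{equation}\label{pairshear}
e^{\lambda(w_t(X_1)+w_t(X_2))}\mu[\xi]=e^{\lambda^2\sigma_t^2}\,\frac{\calZ[\xi^\lambda]}{\calZ[\xi]}\cdot\big(\text{image of }\mu[\xi^\lambda]\text{ under the shift by }\lambda\varphi_t\big).
\end{equation}
Hence the convex function $A(\lambda):=\log\av{e^{\lambda(w_t(X_1)+w_t(X_2))}}$ has mean $\lambda^2\sigma_t^2$. Applying Fatou's lemma to $(A(\lambda)+A(-\lambda))/\lambda^2$ as $\lambda\to0$ gives $\E\Var(w_t(X_1)+w_t(X_2))\le2\sigma_t^2$. By Lemma \ref{l:cr}\ref{cra}, this variance is at least $2\Var w_t(X_1)=\av{(w_t(X_1)-w_t(X_3))^2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:meet}]
Take $K=\lceil L^4\rceil$ and $\ell=u/K$. The bound is trivial if $\ell<\ell_0$, so assume $\ell\ge\ell_0$. By Lemmas \ref{l:tube} and \ref{l:transfer}, the event $\{X_3\in\m{Par}(X_1)\}$ is negligible. By Lemma \ref{l:sts} and Chebyshev's inequality,
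\[
\Pr\big(X_3\notin\m{Tube}(X_1)\big)\le\frac{(K+1)u}{2\delta^2\ell^{4/3}}\le CK^{7/3}u^{-1/3}.
\]
If the paths do not meet in $W$, one of these two events occurs.
\end{proof}

We end the section with the corresponding estimate at a single time.

\begin{corollary}\label{c:gap}
For $t\in[2m,T-2m]$ and $0<r\le4L^2m^{2/3}$,
\[
\Pr\big(|X_1(t)-X_3(t)|>r\big)\le CL^{11}r^{-1/2}.
\]
\end{corollary}

\begin{proof}
Write $r=4L^2(2u)^{2/3}$, so that $u\le m/2$. We may assume $u\ge1$, as otherwise the bound is trivial. By \eqref{devneg}, outside a negligible event $X_1-X_3$ is within $r/2$ of an affine function on $[t-u,t+u]$. Suppose the paths also meet in both $[t-u,t]$ and $[t,t+u]$. Then the affine function is at most $r/2$ in absolute value at both meeting times, and hence at $t$. Thus $|X_1(t)-X_3(t)|\le r$. By Proposition \ref{p:meet}, one of the meetings fails with probability at most $CL^{10}u^{-1/3}\le CL^{11}r^{-1/2}$.
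\end{proof}

\section{Upper bound on the overlap difference}\label{sec:upper}

In this section, we use the meeting estimate to compare $O_{12}$ with $O_{13}$.

\begin{proposition}\label{p:upper}
Under \eqref{scales}, $\Ex[O_{12}-O_{13}]\le CL^{14}\e^{1/3}T$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:local}\ref{locb}, the times within $2m+1$ of $0$ or $T$ contribute at most $Cm$. It thus suffices to show that for every unit interval $I\subset[2m,T-2m]$ with integer endpoints,
\begin{equation}\label{unit}
\Ex[O^I_{12}-O^I_{13}]\le CL^{14}\e^{1/3}.
\end{equation}

Let $J$ be the smallest closed interval containing $I$ at both of whose endpoints $X_2=X_3$. It exists because the paths agree at times $0$ and $T$. Let $\mathcal S$ be the involution that exchanges $X_2$ and $X_3$ on $J$. It fixes $X_2+X_3$ and flips the signs of a set of excursions of $X_2-X_3$ that is determined by $|X_2-X_3|$. So $\mathcal S$ preserves $\B^{\otimes4}$, and by \ref{switch} it preserves $M^{\otimes4}$.

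We have $O^I_{13}=O^I_{12}\circ\mathcal S$, and $\mathcal S$ changes $O_{12}+O_{34}$ by
\[
\Delta:=O^J_{13}+O^J_{24}-O^J_{12}-O^J_{34}.
\]
A change of variables gives $\av{O^I_{13}}=\av{O^I_{12}\,e^{s\Delta}}$. Therefore
\begin{equation}\label{swapbd}
\av{O^I_{12}-O^I_{13}}=\av{O^I_{12}(1-e^{s\Delta})}\le\big\langle O^I_{12}\min\{1,\e(O^J_{12}+O^J_{34})\}\big\rangle .
\end{equation}

By Lemma \ref{l:local}\ref{locb}, outside a negligible event $O_{12}$ and $O_{34}$ are at most $L^2$ on every unit interval with integer endpoints. By the same lemma and the Cauchy--Schwarz inequality, the negligible event contributes at most $Ce^{-cL^2}$ to the expectation of \eqref{swapbd}. On its complement, the integrand is at most $6L^4\min\{1,\e|J|\}$.

Proposition \ref{p:meet}, applied on both sides of $I$, gives $\Pr(|J|>2u+1)\le CL^{10}u^{-1/3}$ for $1\le u\le m$. Hence
\[
\Ex\min\{1,\e|J|\}=\e\int_0^m\Pr(|J|>x)\,dx\le CL^{10}\e^{1/3}.
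\]
This verifies \eqref{unit}.
\end{proof}

\section{Lower bound on the overlap difference}\label{sec:lower}

In this section, we show that Proposition \ref{p:upper} is sharp up to logarithms.

\begin{proposition}\label{p:lower}
Under \eqref{scales}, if $s\ge\e/2$, then $\Ex[O_{12}-O_{13}]\ge cL^{-117}\e^{1/3}T$.
\end{proposition}

\begin{proof}
The interval $[2m,T-2m]$ contains at least $T/2m$ disjoint intervals of length $m$. By Lemma \ref{l:cr}\ref{cra}, it suffices to show for each such interval $W$ that
\begin{equation}\label{window}
\Ex[O^W_{12}-O^W_{13}]\ge cL^{-117}m^{2/3}.
\end{equation}
Let $w$ and $\varphi$ denote $w_t$ and $\varphi_t$ for the midpoint $t$ of $W$. Thus $\varphi$ is a tent with slopes $\pm\frac12$. Let $\mu^\lambda$ be the probability measure proportional to $e^{\lambda(w(X_1)+w(X_2))}\mu$, and let $\nu_\lambda$ be its first marginal. By \eqref{pairshear}, $\mu^\lambda$ is the image of $\mu[\xi^\lambda]$ under the shift by $\lambda\varphi$. Set
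\[
r_0:=L^{24},\qquad B:=2L^2m^{2/3},\qquad\Lambda:=L^3m^{-1/3},\qquad\gamma:=L^{-16}.
\]
We divide the argument into four steps.

\medskip
\noindent\textbf{Step 1.} In this step we show that the field $\Lambda$ moves the path out of its valley. Fix a countable dense set $\mathcal C$ of continuous paths on $W$. For $\Gamma\in\mathcal C$, let $g_\Gamma(X)$ be the fraction of times in $W$ at which $|X-\Gamma|\le r_0$. We claim that with $\P$-probability at least $2/3$ there is a $\Gamma\in\mathcal C$ such that
\begin{equation}\label{valley}
\nu_0(g_\Gamma>0.9)\ge\tfrac34,\qquad\nu_\Lambda(g_\Gamma>0.6)\le\tfrac14 .
\end{equation}

By Corollary \ref{c:gap}, the expected fraction of times in $W$ with $|X_1-X_3|>r_0-1$ is at most $C/L$. We use Markov's inequality and \eqref{devneg}, and take $\Gamma$ within distance $1$ of a sample of $X_3$. With probability tending to $1$ as $\e\downarrow0$, this gives a $\Gamma$ that satisfies the first inequality in \eqref{valley} and has $\dev_W(\Gamma)\le L^2m^{2/3}+2$.

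Next apply \eqref{devneg} to the noise $\xi^\Lambda$. With probability tending to $1$, $\nu_\Lambda$ gives mass at least $3/4$ to paths $X$ with $\dev_W(X-\Lambda\varphi)\le L^2m^{2/3}$. For such $X$, the difference $X-\Gamma$ is within $3L^2m^{2/3}$ of $\Lambda\varphi$ plus an affine function. On one half of $W$, this sum has slope at least $\Lambda/2$ in absolute value. On that half, $|X-\Gamma|\le r_0$ for a time at most
\[
\frac{4(3L^2m^{2/3}+r_0)}{\Lambda}\le\frac{16m}{L}\le0.1m .
\]
So $g_\Gamma(X)\le0.6$, and the claim follows. On the event in the claim, let $\Gamma$ be the first element of $\mathcal C$ satisfying \eqref{valley}, and write $g=g_\Gamma$.

\medskip
\noindent\textbf{Step 2.} We bound the speed at which mass moves. Define
\[
\beta(\lambda):=\iint|w(X)-w(X')|\,\nu_\lambda(dX)\,\nu_\lambda(dX').
\]
For any set $\m A$ of paths, writing the covariance with two independent samples of $\mu^\lambda$ gives
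\begin{equation}\label{flux}
\Big|\frac d{d\lambda}\nu_\lambda(\m A)\Big|=\big|\Cov_{\mu^\lambda}\big(\ind_{\m A}(X_1),\,w(X_1)+w(X_2)\big)\big|\le\beta(\lambda).
\end{equation}
The shift by $\lambda\varphi$ cancels in $w(X)-w(X')$, so $\beta(\lambda)$ has the same law as $\beta(0)$.

Put $D=|w(X_1)-w(X_3)|$. By \eqref{devneg}, the event $\{D>B\}$ is negligible. By Lemma \ref{l:sts} and the Cauchy--Schwarz inequality, $\Ex(D-B)_+\le Ce^{-cL^2}$. Also, $D$ is at most twice the largest of the values of $|X_1-X_3|$ at the endpoints and midpoint of $W$. Corollary \ref{c:gap} then gives $\Pr(D>r)\le CL^{11}r^{-1/2}$ for $r\le B$. We conclude that for every $\lambda$,
\begin{equation}\label{fluxbd}
\E\beta(\lambda)\le CL^{12}m^{1/3},\qquad\E(\beta(\lambda)-B)_+\le Ce^{-cL^2}.
\end{equation}

\medskip
\noindent\textbf{Step 3.} We show that the measure splits with probability about $m^{-1/3}$. On the event of Step 1, let $d(\lambda)$ be the length of the interval
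\[
\big\{z\in[0.6,0.9]:\ \tfrac14\le\nu_\lambda(g>z)\le\tfrac34\big\}.
\]
Off that event, set $d(\lambda)=0$. By \eqref{valley}, for each $z\in[0.6,0.9]$ the function $\lambda\mapsto\nu_\lambda(g>z)$ crosses $[\frac14,\frac34]$ as $\lambda$ runs through $[0,\Lambda]$. So by \eqref{flux},
\[
\int_0^\Lambda\beta(\lambda)\,\ind\big\{\tfrac14\le\nu_\lambda(g>z)\le\tfrac34\big\}\,d\lambda\ge\frac12 .
\]
Integrating over $z$ and taking expectations, we get $\E\int_0^\Lambda\beta(\lambda)d(\lambda)\,d\lambda\ge0.1$. On the other hand, since $d\le1$,
\[
\beta\cdot d\le\gamma\beta+(\beta-B)_++B\,\ind\{d>\gamma\}.
\]
By \eqref{fluxbd}, the first two terms contribute at most $C/L$. Hence there is a deterministic $\lambda\in[0,\Lambda]$ with
\begin{equation}\label{split}
\P(d(\lambda)>\gamma)\ge\frac1{20B\Lambda}=\frac{m^{-1/3}}{40L^5}.
\end{equation}

\medskip
\noindent\textbf{Step 4.} Fix this $\lambda$, and suppose $d(\lambda)>\gamma$. Then there are levels $z_1,z_2$ with $z_2-z_1\ge\gamma$ such that $\nu_\lambda(g\le z_1)\ge\frac14$ and $\nu_\lambda(g>z_2)\ge\frac14$. Thus $g$ has variance at least $\gamma^2/16$ under $\nu_\lambda$. Consider
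\[
f(t,x):=(2r_0m)^{-1/2}\,\ind\big\{t\in W,\ |x+\lambda\varphi(t)-\Gamma(t)|\le r_0\big\}.
\]
It satisfies $\|f\|_2=1$ and $f(X)=(m/2r_0)^{1/2}g(X+\lambda\varphi)$. So under $\mu[\xi^\lambda]$,
\[
\Var f(X_1)\ge\frac{\gamma^2m}{32r_0}=\frac{m}{32L^{56}}.
\]
The function $f$ belongs to a deterministic countable family, so Lemma \ref{l:cr}\ref{crb} applies to it almost surely. As $s\ge1/2m$, we find that $\av{O^W_{12}-O^W_{13}}\ge cmL^{-112}$ for the noise $\xi^\lambda$. This happens with at least the probability in \eqref{split}, and the quantity is always non-negative. Since $\xi^\lambda$ is a white noise, \eqref{window} follows.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In this section, we prove Theorem \ref{main} and Corollary \ref{cor}. We begin with the attractive regime.

\begin{proof}[Proof of Theorem \ref{main} for $\e\ge0$]
We have $\Psi_T(\e)=\log\calZ_T(1,\e)-\log\calZ_T(1,0)$. By Proposition \ref{p:limit}, the limit exists and equals $\phi(\e)-\phi(0)$. By \ref{tail}, $\phi(0)=-1/12$ and
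\[
\E\log\calZ_T(1-\e,0)=-\frac{(1-\e)^2T}{12}+O(T^{1/3}).
\]
Take $\e$ small and $T=\lceil\e^{-4}\rceil$. Propositions \ref{p:interp} and \ref{p:limit} give
\[
\psi(\e)=\frac\e6+\frac2T\int_0^\e\E\av{O_{12}-O_{13}}_{1-\e+s,\,s}\,ds+O(\e^2L).
\]
The integrand is non-negative by Lemma \ref{l:cr}. By Propositions \ref{p:upper} and \ref{p:lower}, the middle term lies between $cL^{-117}\e^{4/3}$ and $CL^{14}\e^{4/3}$. This proves part \ref{mainb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\e<0$]
Since $\Psi_T(\e)\le0$, it suffices to show that $\liminf_T\E\Psi_T(\e)/T\ge0$. Fix $\lambda>0$. Take $W=[0,T]$ and $t=\lfloor T/2\rfloor$ in \ref{shear}. Let $Q^\pm$ be the probability measures proportional to $e^{\pm\lambda X(t)}Q$. They are the images of $Q[\xi^{\pm\lambda}]$ under the shifts by $\pm\lambda\varphi_t$. Hence
\[
\E Q^\pm(X(t))=\pm\lambda\sigma_t^2,\qquad\E\log Q(e^{\pm\lambda X(t)})=\lambda^2\sigma_t^2/2 .
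\]
So each of $Q^\pm$ has mean relative entropy $\lambda^2\sigma_t^2/2\le\lambda^2T/8$ with respect to $Q$. Jensen's inequality yields
\[
\E\Psi_T(\e)\ge\e\,\E\,Q^+\otimes Q^-(O)-\lambda^2T/4 .
\]

We have $\varphi_t(r)\ge\frac13\min\{r,T-r\}$. By Lemma \ref{l:dev} with $m=T$, samples from $Q^+$ and $Q^-$ do not meet in $[T^{3/4},T-T^{3/4}]$, except with probability $Ce^{-c\log^4T}$. The proof of Lemma \ref{l:local}\ref{locb} applies to $Q^+\otimes Q^-$ on unit intervals with integer endpoints, because the tilts only change the law $\nu$ of the endpoints. By the Cauchy--Schwarz inequality, $\E\,Q^+\otimes Q^-(O)\le CT^{3/4}$ for large $T$. Letting $T\to\infty$ and then $\lambda\downarrow0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\e<0$ we have $\mu_\e(O\ge aT)\le\exp(\e aT-\Psi_T(\e))$, which tends to $0$ in probability.

For small $\e>0$, write $D(\e):=\psi(\e)-\e/6>0$. Markov's inequality gives
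\[
\mu_\e(O\ge aT)\le e^{\Psi_T(2\e)-\Psi_T(\e)-\e aT},\qquad\mu_\e(O\le aT)\le e^{\e aT-\Psi_T(\e)}.
\]
It follows that $\mu_\e(\m A_\e)\to1$ in probability, where
\[
\m A_\e:=\Big\{\frac{D(\e)}{2\e}\le\frac OT-\frac16\le\frac{D(2\e)}{\e}\Big\}.
\]
With Theorem \ref{main}\ref{mainb}, this proves (a).

For (b), let $C'$ be a large constant. First take $\e=\delta^3|\log\delta|^{-C'}$, so that $D(\e)\le\e\delta/2$. With probability tending to $1$,
\[
Q^{\otimes2}\big(O\ge(\tfrac16+\delta)T\big)\le e^{\Psi_T(\e)-\e(1/6+\delta)T}\le e^{-\e\delta T/4}.
\]
Next take $\e=\delta^3|\log\delta|^{C'}$, so that $D(\e)\ge2\e\delta$. Then $\m A_\e\subset\{O\ge(\frac16+\delta)T\}$. With probability tending to $1$,
\[
Q^{\otimes2}(\m A_\e)\ge\mu_\e(\m A_\e)\,e^{\Psi_T(\e)-\e T/6-D(2\e)T}\ge e^{-D(2\e)T}.
\]
Since $D(2\e)\le\delta^4|\log\delta|^C$ for a suitable $C$, the proof is complete.
\end{proof}

\end{document}
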